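\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\leb}{\mathcal{L}}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title[Lattice points in random convex bodies]{Spatially independent martingales and the lattice point problem for convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $d\ge2$, we construct random convex bodies of positive curvature whose dilates by $R$ have lattice point error $O(R^{(d-1)/2}(\log R)^{(d-1)/(2d)})$. Almost surely, this holds for all radii, centres and lattices at once, and the order is attained. The boundary is of class $C^k$ for any prescribed $k<2d/(d-1)$. In particular, there are $C^3$ ovals which satisfy the bound conjectured in the Gauss circle problem, and which match the classical $\Omega$-estimate of Hardy and Nowak up to a constant. The proof expresses the body as the limit of a spatially independent martingale, in the spirit of Shmerkin and Suomala, and pairs it with a family of signed lattice measures.
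\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and overview}

Counting the integer points in a large disc is among the oldest problems of analytic number theory. The count is close to the area, and the error is expected to be roughly the square root of the perimeter, as if different parts of the boundary contributed independently. In this article we construct convex bodies for which this independence is real, and determine the exact order of the error.

Let $K\subset\R^d$, $d\ge2$, be a convex body with the origin in its interior. Given $R>0$, $x\in\R^d$ and a lattice $\Lambda$ of covolume one, write
\[
D_K(R,\Lambda,x)=\#\bigl(\Lambda\cap(RK+x)\bigr)-R^d\leb^d(K),
\]
and $D_K(R)=D_K(R,\Z^d,0)$. We say that $K$ is \textbf{curved} if its boundary is $C^2$ and has positive Gaussian curvature everywhere. Curvature is what makes a large error unavoidable; for polytopes the error can be a power of $\log R$ \cite{Skriganov}.

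We recall some classical facts, and refer to \cite{IKKN} for a survey. If $K$ is curved and smooth, then Hlawka \cite{Hlawka} proved that $D_K(R)=O(R^{d(d-1)/(d+1)})$. In the opposite direction, Nowak \cite{Nowak85,Nowak91}, extending Hardy's theorem for the disc \cite{Hardy}, showed that
\begin{equation}\label{eq:omega}
\limsup_{R\to\infty}\frac{|D_K(R)|}{R^{\frac{d-1}{2}}(\log R)^{\frac{d-1}{2d}}}>0.
\end{equation}
The exponent $(d-1)/2$ is conjectured to be correct for the disc and for smooth ovals, and in higher dimensions for generic bodies; see \cite{Gotze} for ellipsoids. It is known to be correct in mean square over translations \cite{Kendall}.

Bounds valid for \emph{all} large $R$ are much weaker, even if one is free to choose the body. In the plane, Huxley \cite{Huxley} obtained the exponent $131/208$ for curved bodies with $C^3$ boundary, and Li and Yang \cite{LiYang} obtained $0.6289\ldots$ for the disc. For the ball in $\R^3$, Heath-Brown \cite{HB99} obtained $21/16$. For $d\ge4$, the smallest exponent known to us is $d/2$, which holds for almost all ellipsoids by work of Jarn\'{\i}k \cite{Jarnik} and Schmidt \cite{Schmidt}. All of these are understood up to a factor $R^\e$. The closest results to ours are those of Popov \cite{Popov} and of Chamizo and Pastor \cite{ChamizoPastor}, who reach the exponent $(d-1)/2$ for $d=2,3$ and certain regions bounded by paraboloids. Those regions have corners or edges, and the proofs use quadratic exponential sums, which requires the paraboloid to be aligned with the lattice.

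This leaves a basic question. \emph{Is there any curved convex body with $D_K(R)=O(R^{(d-1)/2+\e})$ for all $\e>0$? If so, can the order in \eqref{eq:omega} be the true one?} We answer both parts affirmatively, in all dimensions. Our results can be summarized as follows.

\begin{enumerate}
\item A small random perturbation of any smooth curved body almost surely has error of exactly the order in \eqref{eq:omega}. To the best of our knowledge, the exact order was not previously known for any curved body.
\item The upper bound is uniform over all centres, and over all lattices in any compact family. In particular, it has no exceptional rotations.
\item The boundary can be taken $C^k$ for any $k<2d/(d-1)$. In the plane this means $k<4$, so the bodies belong to the class covered by Huxley's theorem.
\end{enumerate}
Our method gives nothing new for the disc, or for any body with $C^\infty$ boundary. Remark \ref{rem:smoother} describes what it gives for larger finite $k$.

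The main idea comes from the work of Shmerkin and Suomala \cite{SS} on random fractals, which in turn builds on \cite{PeresRams}. They pair a martingale of random functions, whose increments are independent in distant regions, with a parametrized family of measures. Hoeffding's inequality controls each increment so strongly that one can take a union bound over a fine net of parameters. We apply this scheme to the functions $\PP(y\in K\,|\,\BB_n)$, and to the difference between lattice counting measure and Lebesgue measure. Their theorems do not apply directly, because these measures are signed and have atoms. In place of their Frostman condition we use Poisson summation and a count of nearly parallel lattice vectors.

The error term has long been modelled by a random trigonometric series \cite{HB92,Bleher}, and this model predicts the power of the logarithm. Random curves were used by Sinai \cite{Sinai} and Major \cite{Major} to obtain Poisson limit laws for lattice points in thin strips.

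\subsection{General setup and main result}\label{subsec:setup}

Fix a curved body $K_0$ with $C^\infty$ boundary and the origin in its interior. Let $g_0$ be its gauge, that is, the positively $1$-homogeneous function with $K_0=\{g_0\le1\}$. Fix also a non-integer $k>2$, a small $\delta\in(0,1)$, and a smooth function $\phi\colon\R^d\to[0,1]$ which equals $1$ on $B(0,1)$ and vanishes outside $B(0,2)$.

For $j\ge1$, let $s_j=2^{-j}$ and let $\ZZ_j$ be a maximal $s_j$-separated subset of the unit sphere. For $z\in\ZZ_j$ and $y\neq0$, put $\phi_{j,z}(y)=\phi\bigl((y/|y|-z)/s_j\bigr)$. Let $\theta_{j,z}$ be independent random variables, uniform on $[0,2\pi]$, and define
\begin{equation}\label{eq:model}
u_j=\sin\Bigl(\sum_{z\in\ZZ_j}\theta_{j,z}\phi_{j,z}\Bigr),\qquad
g=g_0\exp\Bigl(\delta\sum_{j=1}^\infty s_j^k u_j\Bigr),\qquad K=\{g\le1\},
\end{equation}
with $g(0)=0$. The role of the sine is to make $u_j(y)$ bounded, with a law that does not depend on $y$.

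\begin{thm}\label{thm:main}
Let $d\ge2$, let $2<k<\frac{2d}{d-1}$ be a non-integer, and let $\delta$ be sufficiently small. Then every realization of $K$ is a curved convex body with boundary of H\"older class $C^k$, and $\|g-g_0\|_{C^k}=O(\delta)$ on the unit sphere. Moreover, the following hold almost surely.
\begin{enumerate}
\item[\emph{(i)}] For each compact set $\UU\subset\mathrm{SL}_d(\R)$ there are a deterministic $C$ and a random $R_*<\infty$ such that
\[
|D_K(R,U\Z^d,x)|\le C\,R^{\frac{d-1}{2}}(\log R)^{\frac{d-1}{2d}}
\]
for all $R\ge R_*$, $U\in\UU$ and $x\in\R^d$.
\item[\emph{(ii)}] For every lattice $\Lambda$ of covolume one,
\[
\limsup_{R\to\infty}\frac{|D_K(R,\Lambda,0)|}{R^{\frac{d-1}{2}}(\log R)^{\frac{d-1}{2d}}}>0.
\]
\end{enumerate}
\end{thm}

Part (i) is proved in Section \ref{sec:upper}. Part (ii) does not follow from \eqref{eq:omega}, since $K$ is not smooth, and we prove it in Section \ref{sec:lower}.

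\section{Notation}

We write $e(t)=\exp(2\pi it)$ and $\widehat w(\xi)=\int w(y)e(-y\cdot\xi)\,dy$. Lebesgue measure is $\leb^d$, and the dual lattice of $\Lambda$ is $\Lambda^*$. The sine of the angle between nonzero vectors $\xi,\xi'$ is denoted by $\angle(\xi,\xi')$. It defines a metric on the lines through the origin.

Both $X\lesssim Y$ and $X=O(Y)$ mean $|X|\le CY$, and $X\approx Y$ means $X\lesssim Y\lesssim X$. Implicit constants are deterministic. They may depend on the data of Section \ref{subsec:setup}, on a compact set $\UU\subset\mathrm{SL}_d(\R)$ which is fixed from now on, and on the order of a derivative. They may also depend on a decay exponent $A\ge 2d+2$, which can be taken as large as we wish.

\section{The setting}

\subsection{A class of random convex bodies}

Let $\BB_n$ be the $\sigma$-algebra generated by the $\theta_{j,z}$ with $j\le n$, and set
\[
\e_n=\delta s_n^k,\qquad g_n=g_0\exp\Bigl(\sum_{j=1}^n\e_ju_j\Bigr),\qquad K_n=\{g_n\le1\},\qquad v_n=\frac{\log g_n}{\e_n}.
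\]
Note that $\e_n\le s_n^2$. Fix a compact annulus $\Omega$, not containing the origin, whose interior contains the unit sphere and all the sets $\{|\log g_n|\le3\}$. For $z\in\ZZ_n$, let $y_z=z/g_n(z)\in\partial K_n$, and let $\nu_z$ be the outer unit normal to $K_n$ at $y_z$.

\begin{lemma}\label{lem:geometry}
If $\delta$ is small enough, then the first assertion of Theorem \ref{thm:main} holds. Moreover, for all realizations:
\begin{enumerate}
\item[\emph{(i)}] $|\partial^\alpha g_n|\lesssim s_n^{-\max(|\alpha|-2,0)}$ on $\Omega$.
\item[\emph{(ii)}] The body $K_n$ is convex with principal curvatures $\approx1$, and its Gauss map is bi-Lipschitz, uniformly in $n$. In particular, the normals $\nu_z$, $z\in\ZZ_n$, are $\gtrsim s_n$ apart.
\item[\emph{(iii)}] Let $C_0\ge1$, let $n$ be large in terms of $C_0$, and let $y_0\in\partial K_n$. Take orthonormal coordinates centred at $y_0$, with last axis along the outer normal. Then, near $y_0$, the boundary $\partial K_n$ is the graph
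\[
\{(s_np,\,s_n^2h(p)):p\in\R^{d-1},\ |p|\le C_0\},
\]
where $h(0)=0$, $\nabla h(0)=0$, the eigenvalues of $-D^2h$ are $\approx1$, and each derivative of $h$ is $O_{C_0}(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Only $O(1)$ of the functions $\phi_{j,z}$, $z\in\ZZ_j$, are nonzero at any point, so $|\partial^\alpha u_j|\lesssim s_j^{-|\alpha|}$ on $\Omega$. Since $k>2$, summing over $j$ and using the chain rule gives (i). It also shows that $g_n$ and $g$ are $O(\delta)$-close to $g_0$ in $C^2(\Omega)$. The $C^k$ bound follows by splitting the series for the top derivatives of $\log(g/g_0)$, at two points $y,y'$, at the index where $s_j\approx|y-y'|$.

The Hessian of $g_0^2$ is positive definite on $\Omega$. For small $\delta$ the same holds uniformly for $g_n^2$ and $g^2$. Hence $K_n$ and $K$ are curved, and $\nabla(g_n^2)$ is a uniformly bi-Lipschitz homogeneous map, which gives (ii).

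Finally, let $\tilde h$ be the function whose graph is $\partial K_n$ near $y_0$. Differentiating $g_n(p,\tilde h(p))=1$ repeatedly and using (i), we get $|\partial^\alpha\tilde h|\lesssim s_n^{2-|\alpha|}$ for $|\alpha|\ge2$. Take $h(p)=s_n^{-2}\tilde h(s_np)$.
\end{proof}

The martingale that we use has an explicit form. Let $Z=\sum_{j\ge1}2^{-jk}\sin\theta_j$, where the $\theta_j$ are independent and uniform on $[0,2\pi]$. Then $Z$ is symmetric and $|Z|<1$. Its characteristic function is $\prod_jJ_0(2^{-jk}\tau)$. This decays faster than any power of $\tau$, because the Bessel function satisfies $|J_0(\tau)|\le\min(1,C|\tau|^{-1/2})$. So $Z$ has a $C^\infty$ density $f$. The function $F(v)=\PP(Z\le-v)$ is therefore smooth; it equals $1$ for $v\le-1$ and $0$ for $v\ge1$. Define
\[
\mu_n(y)=F(v_n(y)),\qquad\mu_n(0)=1.
\]

\begin{lemma}\label{lem:martingale}
We have $\mu_n\in C_c^\infty(\R^d)$, and for every $y$,
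\begin{equation}\label{eq:martingale}
\mu_n(y)=\PP(y\in K\,|\,\BB_n)=\int\one_{\exp(\e_nv)K_n}(y)f(v)\,dv.
\end{equation}
Moreover, $\mu_{n+1}=F(2^kv_n+u_{n+1})$, and both $\mu_{n+1}-\mu_n$ and $\one_K-\mu_n$ vanish where $|v_n|\ge1$.
\end{lemma}

\begin{proof}
Fix $y\ne0$ and $j$. By the maximality of $\ZZ_j$, we have $\phi_{j,z}(y)=1$ for some $z$. Hence the argument of the sine in \eqref{eq:model} is uniform modulo $2\pi$. It follows that $\log g(y)-\log g_n(y)$ is independent of $\BB_n$ and has the law of $\e_nZ$, which gives \eqref{eq:martingale}. The other claims follow from $v_{n+1}=2^kv_n+u_{n+1}$ and $|\log g-\log g_n|<\e_n$.
\end{proof}

Thus $(\mu_n(y))_n$ is a martingale for each $y$. To express its spatial independence, we use the partition of unity
\[
\chi_z=\phi_{n,z}\Big/\sum_{z'\in\ZZ_n}\phi_{n,z'},\qquad z\in\ZZ_n.
\]
Given $\BB_n$, the functions $\chi_z(\mu_{n+1}-\mu_n)$ and $\chi_z(\one_K-\mu_n)$ depend only on those $\theta_{j,z'}$ with $j>n$ and $|z'-z|\le3s_n$. Consequently:
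\begin{equation}\label{eq:SI}
\parbox{0.84\textwidth}{$\ZZ_n$ splits into $O(1)$ classes such that, given $\BB_n$, the functions attached to different $z$ in the same class are independent.}
\end{equation}

\subsection{A parametrized family of signed measures}

For $t=(R,U,x)$ with $U\in\UU$, write $\Lambda=U\Z^d$ and
\[
\eta_t(w)=\sum_{p\in\Lambda}w\Bigl(\frac{p-x}{R}\Bigr)-R^d\int w\,d\leb^d.
\]
We put
\[
Y_n^t=\eta_t(\mu_n),\qquad Y^t=\eta_t(\one_K)=D_K(R,\Lambda,x).
\]
If $w\in C_c^\infty(\R^d)$, then Poisson summation gives
\begin{equation}\label{eq:poisson}
\eta_t(w)=R^d\sum_{m\in\Lambda^*\setminus\{0\}}\widehat w(Rm)\,e(-m\cdot x).
\end{equation}

We treat the radii in dyadic blocks. Let $T$ be a large power of $2$, let $\Gamma_T$ be the set of parameters with $T/4\le R\le4T$, and define
\[
M_n=\frac1{T\e_n},\qquad M_*=(\log T)^{1/d},\qquad V=(TM_*)^{\frac{d-1}2}.
\]
Here $V$ is the size of the error that we aim for. After dilation by $R$, the function $\mu_n$ falls from $1$ to $0$ across a layer of thickness about $1/M_n$, so $M_n$ is the frequency seen at step $n$. We only use indices with $M_n\ge M_*$, and these are large when $T$ is large.

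\section{Large deviations at a single scale}

In this section we drop the index $n$ from $s_n$, $\e_n$ and $M_n$.

\subsection{Fourier transforms of pieces of the boundary layer}

We use the following standard forms of the method of stationary phase; see \cite[Section 7.7]{Hormander}.

\begin{lemma}\label{lem:phase}
Let $h$ be as in Lemma \ref{lem:geometry}(iii). Let $W$ be supported in $|p|\le C_0/2$, with each derivative $O(1)$, and put
\[
I(\zeta,\lambda)=\int W(p)\,e(-\zeta\cdot p-\lambda h(p))\,dp.
\]
There is $C_1$, depending on $C_0$ but not on $W$, such that:
\begin{enumerate}
\item[\emph{(i)}] $|I(\zeta,\lambda)|\lesssim(1+|\lambda|)^{-(d-1)/2}$ for all $\zeta,\lambda$.
\item[\emph{(ii)}] If $|\zeta|\ge C_1(1+|\lambda|)$, then $|I(\zeta,\lambda)|\lesssim_N|\zeta|^{-N}$ for every $N$.
\item[\emph{(iii)}] If $\lambda\ge1$, then
\[
I(0,\lambda)=\lambda^{-\frac{d-1}2}\Bigl(e^{i\pi(d-1)/4}\,|\det D^2h(0)|^{-1/2}\,W(0)+O(1/\lambda)\Bigr).
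\]
\end{enumerate}
\end{lemma}

Fix a smooth function $\psi_0\ge0$ which equals $1$ on $[-1,1]$ and is supported in $[-2,2]$.

\begin{defn}
A \textbf{piece} at $z\in\ZZ_n$ is any of the functions
\[
\chi_z(\mu_{n+1}-\mu_n),\qquad\chi_z\,\psi_0(v_n),\qquad\e\chi_z\,\partial_i\mu_n\quad(1\le i\le d).
\]
\end{defn}

By Lemmas \ref{lem:geometry} and \ref{lem:martingale}, every piece has the form $G(y,v_n(y))$. Here $G(y,v)$ vanishes unless $|y/|y|-z|\le2s$ and $|v|\le2$, and $|\partial_y^\alpha\partial_v^lG|\lesssim s^{-|\alpha|}$ for $y\in\Omega$.

\begin{lemma}\label{lem:piece}
Let $n$ be large and let $w$ be a piece at $z$. For $\xi\ne0$, write $\sigma=s+1/(s|\xi|)$. Then
\begin{equation}\label{eq:piece}
|\widehat w(\xi)|\lesssim\e\Bigl(\frac{s}{\sigma|\xi|}\Bigr)^{\frac{d-1}2}(1+\e|\xi|)^{-A}\Bigl(1+\frac{\angle(\xi,\nu_z)}{\sigma}\Bigr)^{-A}.
\end{equation}
\end{lemma}

\begin{proof}
The support of $w$ lies within $O(s)$ of $y_z$. Use the coordinates of Lemma \ref{lem:geometry}(iii) at $y_z$, write $\xi=(\xi',\xi_d)$, and substitute
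\[
y(p,q)=(sp,\,s^2h(p)+\e q),\qquad W(p,q)=w(y(p,q)).
\]
Since $\log g_n$ vanishes on the graph,
\[
v_n(y(p,q))=q\int_0^1(\partial_d\log g_n)(y(p,\tau q))\,d\tau,
\]
and the integrand is $\approx1$. Hence $W$ is supported in a fixed ball. All derivatives of $y(p,q)$ of positive order are $O(s)$. Combining this with Lemma \ref{lem:geometry}(i) and the bounds on $G$, we see that each derivative of $W$ is $O(1)$. Integrating first in $q$, we get
\[
|\widehat w(\xi)|=\e s^{d-1}\Bigl|\int\widetilde W(p)\,e\bigl(-s\xi'\cdot p-s^2\xi_dh(p)\bigr)\,dp\Bigr|,
\]
where each derivative of $\widetilde W$ is $O((1+\e|\xi_d|)^{-A})$.

Since $s|\xi|\sigma=1+s^2|\xi|$, the right-hand side of \eqref{eq:piece} equals
\[
\e s^{d-1}(1+s^2|\xi|)^{-\frac{d-1}2}(1+\e|\xi|)^{-A}\Bigl(1+\frac{s|\xi'|}{1+s^2|\xi|}\Bigr)^{-A}.
\]
If $s|\xi'|\ge C_1(1+s^2|\xi_d|)$, then each of the three brackets is $\lesssim s|\xi'|$, and the claim follows from Lemma \ref{lem:phase}(ii). Otherwise the last bracket is $\approx1$, and in the first two we may replace $|\xi|$ by $|\xi_d|$. The claim then follows from Lemma \ref{lem:phase}(i).
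\end{proof}

Since the normals are separated, for every $\xi\ne0$ and $\sigma\ge s$ we have
\begin{equation}\label{eq:sum-normals}
\sum_{z\in\ZZ_n}\Bigl(1+\frac{\angle(\xi,\nu_z)}{\sigma}\Bigr)^{-d}\lesssim(\sigma/s)^{d-1}.
\end{equation}
As a first consequence, we sum \eqref{eq:piece} over the pieces $\e\chi_z\partial_i\mu_n$ and obtain
\begin{equation}\label{eq:mu-decay}
|\widehat{\mu_n}(\xi)|\lesssim|\xi|^{-\frac{d+1}2}(1+\e|\xi|)^{-A}\qquad\text{if }s^2|\xi|\gtrsim1.
\end{equation}

\subsection{Nearly parallel lattice vectors}

According to Lemma \ref{lem:piece}, the piece at $z$ only feels the frequencies which are nearly parallel to $\nu_z$. We will have to know how often two frequencies share a piece.

\begin{lemma}\label{lem:pairs}
Let $\Lambda=U\Z^d$ with $U\in\UU$, and let $L,\tau>0$. The number of non-collinear pairs $m,m'\in\Lambda^*$ with $L\le|m|,|m'|<2L$ and $\angle(m,m')\le\tau$ is $O(L^{2d}\tau^{d-1})$.
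\end{lemma}

\begin{proof}
We may assume $L\gtrsim1$, as otherwise there are no such pairs. After a linear change of variables, it is enough to count non-collinear pairs in $\Z^d$, of length $O(L)$, all of whose $2\times2$ minors are at most $r=CL^2\tau$ in absolute value. By symmetry we may assume that $|m_1|=\max_i|m_i|$.

Fix $m_1,m_1'$, for which there are $O(L^2)$ choices, and let $q$ be their greatest common divisor. The integers $m_1m_i'-m_1'm_i$, $2\le i\le d$, are multiples of $q$, and they are not all zero. Hence $q\le r$, and each of them takes at most $3r/q$ values. A given value determines $m_i$ modulo $m_1/q$, and then $m_i$ determines $m_i'$. So it arises from at most $2q+1$ pairs $(m_i,m_i')$. This leaves $O(r)$ choices for each $i\ge2$, and $O(L^2r^{d-1})$ choices in total.
\end{proof}

\subsection{The large deviation estimate}

Define
\[
E_n=V\Bigl(\frac{M_*}{M}\Bigr)^{1/4}+\sqrt{\log T}\,(TMs)^{\frac{d-1}2},\qquad
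E_n'=\sqrt{\log T}\,\frac{(T^2s)^{\frac{d-1}2}}{M}.
\]

\begin{lemma}\label{lem:majorants}
Let $T$ be large, $t\in\Gamma_T$ and $M\ge M_*$. There are $\BB_n$-measurable numbers $a_z,b_z\ge0$ such that $|\eta_t(w)|\le a_z+b_z$ for every piece $w$ at $z$, and
\[
\sum_za_z+\Bigl(\log T\sum_zb_z^2\Bigr)^{1/2}\lesssim E_n.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:poisson} and Lemma \ref{lem:piece}, we have $|\eta_t(w)|\le C\sum_{m\ne0}\omega_z(m)$, where
\[
\omega_z(m)=\frac{T^{\frac{d-1}2}}{M}\Bigl(\frac{s}{\sigma_m|m|}\Bigr)^{\frac{d-1}2}\Bigl(1+\frac{|m|}M\Bigr)^{-A}\Bigl(1+\frac{\angle(m,\nu_z)}{\sigma_m}\Bigr)^{-A}
\]
and $\sigma_m=s+1/(sT|m|)$. Write each $m\ne0$ as $jm_0$, with $j\ge1$ and $m_0\in\Lambda^*$ primitive. Call $m$ \emph{short} if $M<M_*^2$ and $|m_0|\le M_*$; in particular, no vector is short when $M\ge M_*^2$. Let $a_z$ be the sum of $C\omega_z(m)$ over the short vectors, and let $b_z$ be the sum over the others.

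We first consider the short vectors. If $M<M_*^2$, then $s^2T\ge1$ because $k>2$, and so $\sigma_m\approx s$. Using \eqref{eq:sum-normals} and $j^{-(d-1)/2}\le j^{-1/2}$,
\begin{align*}
\sum_za_z&\lesssim\frac{T^{\frac{d-1}2}}{M}\sum_{|m_0|\le M_*}|m_0|^{-\frac{d-1}2}\sum_{j\ge1}j^{-1/2}\Bigl(1+\frac{j|m_0|}M\Bigr)^{-A}\\
&\lesssim\frac{T^{\frac{d-1}2}}{M^{1/2}}\sum_{|m_0|\le M_*}|m_0|^{-d/2}\lesssim V\Bigl(\frac{M_*}M\Bigr)^{1/2}.
\end{align*}

We turn to the other vectors. For dyadic $L\gtrsim1$, let $b_z^L$ be the part of $b_z$ coming from $L\le|m|<2L$. On this shell, $\sigma_m\approx\sigma:=s+1/(sTL)$. Expand the square of $b_z^L$ and sum over $z$. By the triangle inequality for $\angle$ and \eqref{eq:sum-normals},
\begin{equation}\label{eq:square}
\sum_z(b_z^L)^2\lesssim\frac{T^{d-1}}{M^2L^{d-1}}\Bigl(1+\frac LM\Bigr)^{-2A}\sum_{m,m'}\Bigl(1+\frac{\angle(m,m')}\sigma\Bigr)^{-d},
\end{equation}
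where $m,m'$ range over the vectors in the shell which are not short.

Apply Lemma \ref{lem:pairs} with $\tau=2^i\sigma$, $i\ge0$. It shows that the non-collinear pairs contribute $O(L^{2d}\sigma^{d-1})$ to the last sum. Since $1/(sT)=M\e/s\le Ms$, we have $L\sigma\le(L+M)s$.

The number of collinear pairs is at most $\sum(4L/|m_0|)^2$, summed over the primitive vectors that occur. Put $Q=M_*$ if $M<M_*^2$, and $Q=1$ otherwise. Then $Q\lesssim|m_0|<2L$, so this number is $O(L^d\log(2+L/Q))$.

Insert these bounds into \eqref{eq:square}, take square roots and sum over $L$. The terms with $L\approx M$ dominate, so by Minkowski's inequality
\[
\Bigl(\sum_zb_z^2\Bigr)^{1/2}\lesssim T^{\frac{d-1}2}\Bigl(\frac{\log(2+M/Q)}{M}\Bigr)^{1/2}+(TMs)^{\frac{d-1}2}.
\]
For both choices of $Q$ we have $\log(2+M/Q)\lesssim(M/M_*)^{1/2}$. Also,
\[
\sqrt{\log T}\;T^{\frac{d-1}2}M^{-1/2}=V(M_*/M)^{1/2}.
\]
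The lemma follows.
\end{proof}

The next proposition is the counterpart of \cite[Lemma 3.4]{SS}, and it is where spatial independence enters. We use Hoeffding's inequality \cite{Hoeffding}: if the $X_i$ are independent with mean zero, and $|X_i|\le c_i$, then
\[
\PP\Bigl(\Bigl|\sum_iX_i\Bigr|>r\Bigr)\le2\exp\Bigl(-\frac{r^2}{2\sum_ic_i^2}\Bigr).
\]

\begin{prop}\label{prop:large-deviation}
For each $B>0$ there is $C_B$ such that the following holds. If $T$ is large, $t\in\Gamma_T$ and $M_n\ge M_*$, then with probability at least $1-T^{-B}$,
\[
|Y_{n+1}^t-Y_n^t|\le C_BE_n\qquad\text{and}\qquad|Y^t-Y_n^t|\le C_B(E_n+E_n').
\]
\end{prop}

\begin{proof}
We condition on $\BB_n$. Let $X_z=\eta_t(\chi_z(\mu_{n+1}-\mu_n))$, so that $Y^t_{n+1}-Y^t_n=\sum_zX_z$. Each $X_z$ has mean zero by \eqref{eq:martingale}, and $|X_z|\le a_z+b_z$. Split $X_z$ into two parts in the ratio $a_z:b_z$. The first parts add up to at most $\sum_za_z$ in absolute value. The second parts have mean zero and are bounded by $b_z$. Apply Hoeffding's inequality to them in each class from \eqref{eq:SI}. It shows that their sum is $O_B\bigl((\log T\sum_zb_z^2)^{1/2}\bigr)$, outside an event of probability $T^{-B}/2$. The first claim now follows from Lemma \ref{lem:majorants}.

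For the second claim, take instead $X_z=\eta_t(\chi_z(\one_K-\mu_n))$. These variables also have mean zero, and \eqref{eq:SI} applies to them. The function $\chi_z(\one_K-\mu_n)$ is not smooth, but its absolute value is at most the piece $w_z=\chi_z\psi_0(v_n)$. Therefore
\[
|X_z|\le\eta_t(w_z)+2R^d\int w_z\,d\leb^d\le a_z+b_z+O(T^ds^{d-1}\e).
\]
There are $O(s^{1-d})$ points in $\ZZ_n$, so the squares of the last terms add up to $O((T^2s)^{d-1}M^{-2})$. We conclude as before, with these terms added to $b_z$.
\end{proof}

\section{Uniform upper bounds}\label{sec:upper}

We first outline the argument. For frequencies up to $M_*$ we use no cancellation at all. After that we follow the martingale one step at a time. This works for as long as $M_ns_n$ is small, by the form of $E_n$. At the last step we pass directly to $Y^t$, which works once $E_n'$ is small. The hypothesis $k<2d/(d-1)$ says precisely that these two ranges overlap. Indeed, it is equivalent to the existence of $\kappa$ with
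\begin{equation}\label{eq:kappa}
\frac{d+1}{2k+d-1}<\kappa<\frac1{k-1}.
\end{equation}
Fix such a $\kappa$, and note that $1/k<\kappa<1$. Let $n_1=n_1(T)$ be the first index with $s_{n_1}\le T^{-\kappa}$, so that $M_{n_1}\approx T^{k\kappa-1}$.

\begin{prop}\label{prop:uniform}
There is $\gamma>0$ such that almost surely, for all sufficiently large dyadic $T$,
\begin{equation}\label{eq:uniform}
|Y^t-Y_n^t|\lesssim V\Bigl(\frac{M_*}{M_n}\Bigr)^{1/4}+T^{\frac{d-1}2-\gamma}
\end{equation}
for all $t=(R,U,x)$ with $T/2\le R\le3T$, and all $n\le n_1$ with $M_n\ge M_*$.
\end{prop}

\begin{proof}
By \eqref{eq:kappa}, both
\[
M_{n_1}s_{n_1}\approx T^{(k-1)\kappa-1}\quad\text{and}\quad(Ts_{n_1})^{d-1}M_{n_1}^{-2}\approx T^{d+1-\kappa(2k+d-1)}
\]
are negative powers of $T$. Also, $M_j$ and $M_js_j$ grow geometrically in $j$. Hence there is $\gamma\in(0,1/2)$ such that $\sum_{j=n}^{n_1}E_j+E'_{n_1}$ is bounded by a constant times the right-hand side of \eqref{eq:uniform}. Write
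\[
Y^t-Y_n^t=(Y^t-Y_{n_1}^t)+\sum_{j=n}^{n_1-1}(Y_{j+1}^t-Y_j^t).
\]
By Proposition \ref{prop:large-deviation}, for each fixed $t\in\Gamma_T$ the bound \eqref{eq:uniform} holds for all the stated $n$, outside an event of probability $O(T^{-B}\log T)$.

By periodicity it is enough to consider $x$ in a fixed ball. Let $\tau=T^{-d-k-1}$. Let $\Gamma_T'\subset\Gamma_T$ consist of the parameters with $R\in\tau\Z$ and $(U,x)$ in a fixed $\tau T^{-2}$-dense set. We can arrange that $\#\Gamma'_T\le T^{C}$, and we take $B=C+1$. By the Borel--Cantelli lemma, almost surely \eqref{eq:uniform} holds on $\Gamma_T'$ for all large dyadic $T$.

Now let $t=(R,U,x)$ be as in the statement. Choose $t^\pm=(R^\pm,U',x')\in\Gamma_T'$ with $\tau\le\pm(R^\pm-R)\le2\tau$, and with $(U',x')$ within $\tau T^{-2}$ of $(U,x)$. Only vectors $p\in\Z^d$ with $|p|\lesssim T$ contribute to any of the sums involved. Since $g$ is Lipschitz, for these vectors
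\[
|g(Up-x)-g(U'p-x')|\le\tau.
\]
So the number of lattice points counted at $t$ lies between the numbers counted at $t^-$ and $t^+$. The volume terms differ by $O(T^{d-1}\tau)$, and therefore
\[
Y^{t^-}-1\le Y^t\le Y^{t^+}+1.
\]
On the other hand, $|\nabla\mu_n|\lesssim1/\e_n\lesssim T^k$, so $|Y_n^{t^\pm}-Y_n^t|\lesssim T^{d+k}\tau\le1$. Hence \eqref{eq:uniform} passes from $t^\pm$ to $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
Let $T\le R<2T$, and let $n$ be the first index with $M_n\ge M_*$. For large $T$ we have $M_n\approx M_*$, $n\le n_1$ and $s_n^2T\ge1$. By \eqref{eq:poisson} and \eqref{eq:mu-decay},
\[
|Y_n^t|\lesssim T^{\frac{d-1}2}\sum_{m\in\Lambda^*\setminus\{0\}}|m|^{-\frac{d+1}2}\Bigl(1+\frac{|m|}{M_n}\Bigr)^{-A}\lesssim(TM_n)^{\frac{d-1}2}\approx V.
\]
Together with Proposition \ref{prop:uniform}, this gives $|Y^t|\lesssim V$. To treat all $\UU$ at once, exhaust $\mathrm{SL}_d(\R)$ by countably many compact sets.
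\end{proof}

\begin{rem}\label{rem:smoother}
The upper bound on $k$ was used only in the choice of $n_1$. For a non-integer $k\ge2d/(d-1)$, choose $n_1$ instead so that $M_{n_1}\approx T^{(d-1)/(d+1)}$. This balances $E_{n_1}'$ against the second term of $E_{n_1}$. The same proof then gives, with the same uniformity,
\[
|D_K(R,\Lambda,x)|\lesssim R^{\frac{d(d-1)}{d+1}\left(1-\frac1k\right)}\sqrt{\log R}.
\]
In the plane, this exponent is smaller than $131/208$ for all $k<18$.
\end{rem}

\section{Lower bounds}\label{sec:lower}

We follow Hardy's method \cite{Hardy}, in which Dirichlet's approximation theorem is used to align the phases of the low frequencies. It requires an asymptotic formula for the Fourier transform of the body. We prove such a formula for $K_n$, and use Proposition \ref{prop:uniform} to return to $K$.

Let $H_n(\xi)=\max_{y\in K_n}y\cdot\xi$ be the support function of $K_n$, and let $H$ be that of $K$. Note that $|H_n(\xi)-H(\xi)|\lesssim\e_n|\xi|$. Let $\mathcal K_n(\xi)\approx1$ be the Gaussian curvature of $\partial K_n$ at the point with outer normal $\xi/|\xi|$. Put
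\[
\Psi_n(\xi)=c_d\,\mathcal K_n(\xi)^{-1/2}\,e(-H_n(\xi)),\qquad c_d=\frac{e^{i\pi(d+1)/4}}{2\pi}.
\]

\begin{lemma}\label{lem:asymptotic}
Fix $\gamma_1\in(0,1)$. If $n$ is large, $\xi\neq0$ and $s_n^2|\xi|\ge|\xi|^{\gamma_1}$, then
\[
\widehat{\one_{K_n}}(\xi)=|\xi|^{-\frac{d+1}2}\Bigl(\Psi_n(\xi)+\overline{\Psi_n(-\xi)}+O(|\xi|^{-\gamma_1})\Bigr).
\]
\end{lemma}

\begin{proof}
Write $s=s_n$, and let $\nu$ be the outer normal. By the divergence theorem,
\[
\widehat{\one_{K_n}}(\xi)=\frac{i}{2\pi|\xi|}\int_{\partial K_n}\frac{\xi\cdot\nu(y)}{|\xi|}\,e(-y\cdot\xi)\,dS(y).
\]
Let $y_\pm$ be the two points where $\nu=\pm\xi/|\xi|$, and let $\vartheta_\pm(y)=\phi((y-y_\pm)/(C_2s))$, where $C_2$ is a large constant. Split the integral using the functions $\vartheta_+$, $\vartheta_-$ and $(1-\vartheta_+-\vartheta_-)\chi_z$, $z\in\ZZ_n$. In the coordinates of Lemma \ref{lem:geometry}(iii), each part is $s^{d-1}$ times an integral as in Lemma \ref{lem:phase}, up to a factor of modulus one.

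For $\vartheta_\pm$ we have $\zeta=0$ and $|\lambda|=s^2|\xi|$. Lemma \ref{lem:phase}(iii) gives the two main terms, with relative error $O(1/(s^2|\xi|))$.

If the part indexed by $z$ is nonzero, then $\angle(\xi,\nu_z)\gtrsim C_2s$ by Lemma \ref{lem:geometry}(ii). For large $C_2$, Lemma \ref{lem:phase}(ii) applies, and bounds this part by $O_N(s^{d-1}(s^2|\xi|)^{-N})$. There are $O(s^{1-d})$ such parts, so their sum is absorbed in the error term once $N$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Fix a realization for which Proposition \ref{prop:uniform} holds for a sequence of compact sets exhausting $\mathrm{SL}_d(\R)$. Fix $\Lambda$, and write $Y(R)$ and $Y_n(R)$ for $Y^t$ and $Y_n^t$ with this lattice and $x=0$. Let $\gamma_1=\frac12(1-\frac2k)$, and fix $\beta>0$ with
\[
\beta d<\min(\gamma_1,\tfrac14,k\kappa-1).
\]

Let $P$ be large. There are $O(P^d)$ vectors $m\in\Lambda^*$ with $P/2\le H(m)\le3P$. By Dirichlet's theorem, there is an integer multiple $R_0$ of $\exp(P^d)$ such that $\log R_0\approx P^d$ and
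\begin{equation}\label{eq:dirichlet}
\operatorname{dist}(R_0H(m),\Z)\le\tfrac1{10}\quad\text{for all these }m.
\end{equation}
Choose a dyadic $T$ with $T\le R_0<2T$, so that $P\approx M_*$. Choose $n$ with $M_n\approx T^\beta$; then $n\le n_1$. Below, $o(\cdot)$ refers to $P\to\infty$, and is uniform in $R=R_0+u$, $|u|\le T^{1/2}$.

By Proposition \ref{prop:uniform}, $Y(R)=Y_n(R)+o(T^{(d-1)/2})$. Expand $Y_n(R)$ using \eqref{eq:poisson}. By \eqref{eq:mu-decay}, the vectors with $|m|>T^{2\beta}$ contribute $o(T^{(d-1)/2})$. For the others, \eqref{eq:martingale} gives
\[
R^d\,\widehat{\mu_n}(Rm)=\int\rho^d\,\widehat{\one_{K_n}}(\rho m)f(v)\,dv,\qquad\rho=R\exp(\e_nv).
\]
Lemma \ref{lem:asymptotic} applies to $\xi=\rho m$, because $s_n^2\approx T^{-2(1+\beta)/k}$ and $|\xi|\gtrsim T$. Moreover,
\[
\rho=R_0\bigl(1+O(T^{-1/2})\bigr),\qquad\rho H_n(m)=\bigl(R_0\exp(\e_nv)+u\bigr)H_n(m)+O(T^{-1/4}).
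\]
All the resulting relative errors are $O(T^{-\min(\gamma_1,1/4)})$, while
\begin{equation}\label{eq:absolute}
\sum_{0<|m|\le T^{2\beta}}|m|^{-\frac{d+1}2}\lesssim T^{\beta(d-1)}.
\end{equation}
By the choice of $\beta$, we obtain
\begin{equation}\label{eq:expansion}
\frac{Y(R_0+u)}{R_0^{(d-1)/2}}=2\operatorname{Re}\sum_{0<|m|\le T^{2\beta}}\frac{c_d\,\lambda_m\,e(-uH_n(m))}{\mathcal K_n(m)^{1/2}\,|m|^{(d+1)/2}}+o(1),
\end{equation}
where $\lambda_m=\int e\bigl(-R_0\exp(\e_nv)H_n(m)\bigr)f(v)\,dv$.

Let $\psi$ be a nonzero Schwartz function on $\R$ such that $\widehat\psi$ is nonnegative and supported in $[1,2]$. Multiply \eqref{eq:expansion} by $P\psi(Pu)$ and integrate over $|u|\le T^{1/2}$. By \eqref{eq:absolute}, the integral of the trigonometric sum can be extended to all of $\R$ at a cost of $o(1)$. The complex conjugate terms then integrate to zero, and the result is
\begin{equation}\label{eq:resonance}
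c_d\sum_{m\ne0}\frac{\lambda_m\,\widehat\psi(H_n(m)/P)}{\mathcal K_n(m)^{1/2}\,|m|^{(d+1)/2}}+o(1).
\end{equation}

Every $m$ that contributes to \eqref{eq:resonance} satisfies \eqref{eq:dirichlet}. For such $m$ and $|v|\le1$,
\[
R_0\exp(\e_nv)H_n(m)=R_0H(m)+O(P/M_n)=R_0H(m)+o(1),
\]
so $\operatorname{Re}\lambda_m\ge1/2$. Also, $\widehat\psi(H_n(m)/P)\gtrsim1$ for $\gtrsim P^d$ vectors $m$, all of length $\approx P$. Hence the absolute value of \eqref{eq:resonance} is $\gtrsim P^{(d-1)/2}$. Since $\int P|\psi(Pu)|\,du=O(1)$, there is $R$ with $|R-R_0|\le T^{1/2}$ and
\[
|Y(R)|\gtrsim(TP)^{\frac{d-1}2}\approx R^{\frac{d-1}2}(\log R)^{\frac{d-1}{2d}}.
\]
Letting $P\to\infty$ completes the proof.
\end{proof}

\end{document}
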